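\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Automorphisms with few fixed points]{Automorphisms with few fixed points and the optimal Fitting height of a large subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite soluble group $G$ have an automorphism of order $n$ with $m$ fixed points, and let $\alpha(n)$ be the number of prime factors of $n$, counted with multiplicity. We prove that the $\alpha(n)$th Fitting subgroup of $G$ has index at most $m^{c\log m}$, where $c$ depends only on $n$. No coprimeness is assumed, and $\alpha(n)$ is best possible for every $n$.
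\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $G$ be a finite group and let $a$ be an automorphism of $G$ of order $n$ with $m$ fixed points. The \emph{Fitting series} of $G$ is defined by $F_0(G)=1$ and $F_{j+1}(G)/F_j(G)=F(G/F_j(G))$. We write $\alpha(n)$ for the number of prime factors of $n$, counted with multiplicity. A question in the Kourovka Notebook \cite[Problem 19.43]{Kou}, which strengthens Problem 13.8(a) of Belyaev and Hartley, asks: \emph{must a soluble $G$ have a subgroup of index bounded in terms of $m$ and $n$, whose Fitting height is bounded in terms of $\alpha(n)$ alone?}

When $n$ is a prime power, Hartley and Turau \cite{HT} showed that $F_{\alpha(n)}(G)$ has bounded index, extending the case of prime order \cite{HM}. When $n$ is coprime to $|G|$, the work of Turull \cite{Tur} and of Hartley and Isaacs \cite{HI} bounds the index of $F_{2\alpha(n)+1}(G)$. Orders with two prime divisors are studied in \cite{Hpre,Kh}, and a recent preprint of Khukhro \cite{Kh2} bounds the Fitting height of $G$ in terms of $m$ and $n$ together. For $m=1$ there are the bounds of Berger \cite{Ber} in the coprime case, and of Dade \cite{Dade} and Jabara \cite{Jab} in general. Ercan and G\"ulo\u{g}lu \cite{EG} obtain linear bounds when $|G|$ is odd and $a$ normalises a Sylow system; see also \cite{GE}.

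We determine the exact height that can be guaranteed. All logarithms are to base $2$.

\begin{theorem}\label{main}
For each $n$ there is a constant $c$ with the following property. If $G$ is a finite soluble group and $a$ is an automorphism of $G$ with $a^n=1$ and $|C_G(a)|=m$, then
\[
\log|G:F_{\alpha(n)}(G)|\leq c(\log m)^2.
\]
\end{theorem}

As far as we know, the height $\alpha(n)$ is new even for coprime automorphisms. It cannot be lowered.

\begin{proposition}\label{sharp}
For each $n>1$ there are finite soluble groups $G$, with an automorphism of order $n$ and $m=1$, for which $|G:F_{\alpha(n)-1}(G)|$ is arbitrarily large.
\end{proposition}

Theorem~\ref{main} does not use the classification of the finite simple groups. The next two results do, through a theorem of Hartley \cite{Har}.

\begin{corollary}\label{cor1}
If a finite group $G$ has an automorphism of order $n$ with $m$ fixed points, then $|G:F_{\alpha(n)}(G)|$ is bounded in terms of $m$ and $n$.
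\end{corollary}

\begin{corollary}\label{cor2}
If a locally finite group has an element of order $n$ with finite centraliser, then some subgroup of finite index has a normal series of length $\alpha(n)$ with locally nilpotent factors.
\end{corollary}

The square in Theorem~\ref{main} enters only through Lemma~\ref{nilp}. We expect that it is unnecessary, but we have not proved this.

\begin{conjecture}
In Theorem~$\ref{main}$, the index is at most $m^c$ for some $c$ depending only on $n$.
\end{conjecture}

Our starting point is the method by which Giudici, Praeger and Spiga \cite{GPS} find regular cycles. The points in short cycles of a permutation are covered by the fixed sets of a few of its powers, so one shows that these sets are too small to cover everything. For linear and affine maps they also exploit the interplay between long cycles and spanning sets. We apply this to the action of $a$ on the characters of one Fitting factor that occur in the next. A cycle of length $t$ on these characters gives a factor $x^t-\zeta$ of the minimal polynomial of $a$ on the next factor. As $a$ has few fixed points, $\zeta\neq1$ almost always, and this produces cycles whose length has one more prime factor. After $\alpha(n)$ steps the cycles are regular, and regular cycles produce fixed points. The use of class two subgroups of consecutive factors goes back to Dade's Fitting chains \cite{Dade}.

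Section~\ref{basic} collects elementary tools, and Section~\ref{symp} treats nonlinear characters. One step of the descent is carried out in Section~\ref{step}, and the whole descent in Section~\ref{series}. The results above are deduced in Section~\ref{end}.

\section{Basic lemmas}\label{basic}

Throughout, $A=\langle a\rangle$ is cyclic of order $n>1$, and constants implied by $O(\cdot)$ depend only on $n$. We write $\|H\|=\log|H|$ and $\|H:K\|=\log|H:K|$. The $r$-part of an integer $t$ is $t_r$, and $o(\xi)$ is the order of a root of unity $\xi$. The algebraic closure of $\F_r$ is $k_r$, and $\widetilde V=V\otimes k_r$ for an $\F_r$-space $V$. We use the standard facts on coprime action \cite[Chapter 5]{Gor}. We also use the fact that $a$ has at most $|C_G(a)|$ fixed points on each $A$-invariant section of $G$.

\begin{definition}
Let $g$ be an invertible linear map over an algebraically closed field $k$. A positive integer $t$ is a \emph{width} of $g$ if the minimal polynomial of $g$ is divisible by $x^t-\zeta$ for some $\zeta\neq0$, that is, if there is a submodule isomorphic to $k[x]/(x^t-\zeta)$.
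\end{definition}

Widths are unchanged when $g$ is multiplied by a scalar. A divisor of a width is a width, and so is a width of a tensor factor.

\begin{lemma}\label{width}
\begin{enumerate}
\item[(a)] If $g$ permutes $t$ independent subspaces cyclically and $g^t$ has width $t'$ on one of them, then $g$ has width $tt'$.
\item[(b)] If $g_2$ has width $t$ and $g_1^{t}$ has width $t'$, then $g_1\otimes g_2$ has width $tt'$. The hypothesis on $g_1$ holds if $g_1$ has width $t'$ coprime to $t$.
\item[(c)] Over $k_r$, the polynomial $x^t-\zeta$ is divisible by $(x-\xi)^{t_r}$ for some $\xi$ with $t_r\,o(\xi)=t\,o(\zeta)$. If $\rho$ is a power of $r$ and $(x-\xi)^\rho$ divides $x^l-1$, then $\rho\,o(\xi)$ divides $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), if $h$ is the minimal polynomial of $g^t$ on one subspace, then $g$ has minimal polynomial $h(x^t)$ on their sum. For (b), apply (a) to the tensor product with a submodule $k[x]/(x^t-\zeta)$. For (c), write $x^t-\zeta=(x^{t'}-\zeta')^{t_r}$ with $t'=t/t_r$. Then $o(\zeta')=o(\zeta)$, and $\zeta'$ is the $t'$th power of a root of unity of order $t'o(\zeta)$. The last assertion is clear.
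\end{proof}

The next lemma is our bound on fixed-point ratios. It is a familiar form of the uncertainty principle.

\begin{lemma}\label{ratio}
Let an orbit of a finite linear group span a nonzero space $X$. A subspace of codimension $c$ misses a proportion at least $c/\dim X$ of the orbit.
\end{lemma}

\begin{proof}
Choose a basis inside the orbit. Each translate of this basis has at least $c$ vectors outside the subspace. Now average over the group.
\end{proof}

For a set $\Theta$ of modules of a group $P$, let $\ker\Theta$ be the intersection of their kernels. The following is a case of Shearer's inequality \cite{CGFS}.

\begin{lemma}\label{shearer}
Let a finite group $Q$ act on a finite group $P$ and preserve a finite set $\Theta$ of $P$-modules. If $\Theta'\subseteq\Theta$ contains a proportion at least $\delta$ of each $Q$-orbit, then $\|P:\ker\Theta'\|\geq\delta\|P:\ker\Theta\|$.
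\end{lemma}

\begin{proof}
Order $\Theta$. Let $K_\theta$ be the kernel of the set of predecessors of $\theta$, and put $w(\theta)=\|K_\theta:K_\theta\cap\ker\theta\|$. Then $\|P:\ker S\|\geq\sum_{\theta\in S}w(\theta)$ for each $S\subseteq\Theta$, with equality for $S=\Theta$. Average over the $Q$-translates of $\Theta'$.
\end{proof}

\begin{lemma}\label{nilp}
A finite nilpotent group $N$ on which $A$ acts has an $A$-invariant abelian subgroup $B$ with $\|N\|\leq(2n+2)\|B\|^2$.
\end{lemma}

\begin{proof}
We may assume that $N$ is a nontrivial $p$-group. Let $B$ be a maximal $A$-invariant abelian normal subgroup, of rank $d$, and put $C=C_N(B)$. Then $|N:C|\leq|B|^d$. Define $H$ by $H/B=\Omega_1(Z(N/B))\cap C/B$.

Commutation is a bilinear map from $H/B\times H/B$ to $\Omega_1(B)$. By maximality of $B$, no nonzero $v\in H/B$ satisfies $[v,v^g]=1$ for all $g\in A$. These conditions are at most $nd$ homogeneous quadratic equations over $\F_p$, so $\dim H/B\leq2nd$ by the Chevalley--Warning theorem. Maximality also gives $Z(H)=B$. Hence the normal subgroup $C_C(H)/B$ of $N/B$ meets $\Omega_1(Z(N/B))$ trivially, and so is trivial. Thus $C/B$ embeds in $\Hom(H/B,B)$, and $\|N\|\leq(1+d+2nd)\|B\|$. Finally $d\leq\|B\|$.
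\end{proof}

Call a finite nilpotent group $Q$ \emph{nearly abelian} if the Sylow subgroups of $Q/Z(Q)$ are elementary abelian. Let $\Irr_r(Q)$ be the set of isomorphism classes of irreducible $k_rQ$-modules. These are the irreducible modules of the Hall $r'$-subgroup $Q_{r'}$. The \emph{mass} of a finite set $\Psi\subseteq\bigcup_r\Irr_r(Q)$ is
\[
\|\Psi\|=\sum_r\ \sum_{\psi\in\Psi\cap\Irr_r(Q)}\dim\psi\cdot\log r .
\]
By the P\'alfy--Wolf theorem \cite[Theorem 3.5]{MW}, a soluble group acting faithfully and completely reducibly on a finite vector space $V$ has order at most $|V|^{9/4}$. So if $\Psi$ is closed under Galois conjugation, then
\begin{equation}\label{PW}
\|Q:\ker\Psi\|\leq3\|\Psi\|.
\end{equation}

Suppose that $A$ acts on $Q$, and write $QA$ for the semidirect product. As $A$ is cyclic, each $\psi\in\Irr_r(Q)$ extends to $QA_\psi$, where $A_\psi$ is its stabiliser. The extension is unique up to a linear character of $A_\psi$.

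\begin{definition}
A subgroup $C\leq A_\psi$ is a \emph{foot} of $\psi$ if $|A_\psi:C|$ is a width of a generator of $A_\psi$ on an extension of $\psi$. Equivalently, the extension has an $A_\psi$-submodule induced from a one-dimensional $C$-module. The \emph{depth} of $\psi$ is the maximum of $\alpha(|A:C|)$ over its feet.
\end{definition}

Depth is invariant under $A$ and under Galois conjugation. It is at least $\alpha(|A:A_\psi|)$, with equality when $\psi$ is linear. By Mackey's formula, $\psi$ is at least as deep as its tensor factor belonging to any Sylow subgroup of $Q$.

\section{Groups of symplectic type}\label{symp}

Let $P$ be a nearly abelian group with a faithful irreducible module $Y$ over an algebraically closed field, and let $e$ be an automorphism of $P$ centralising $Z(P)$. Put $U=P/Z(P)$ and $d=\dim Y$, so that $|U|=d^2$. Commutation gives a nondegenerate alternating form $\beta$ on each Sylow subgroup of $U$. There is an operator $\hat e$ on $Y$ inducing $e$, unique up to a scalar, and we refer to its widths as widths of $Y$. An orthogonal decomposition of $U$ into $e$-invariant subgroups gives a tensor decomposition of $(Y,\hat e)$.

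We need a count that goes back to Hall and Higman \cite{HH}. Let $e$ have order $l$ on $P$, and scale $\hat e$ so that $\hat e^{\,l}=1$. For each root $\omega$ of $x^l-1$, and each positive $j$ up to its multiplicity, let $c_{\omega,j}$ be the number of Jordan blocks of $\hat e$ with eigenvalue $\omega$ and size at least $j$. There are $l$ such numbers. Their sum is $d$, and the sum of their squares is the dimension of the centraliser of $\hat e$. A transversal of $Z(P)$ gives a basis of $\mathrm{End}(Y)$, which $\hat e$ permutes up to scalars. Therefore
\begin{equation}\label{count}
\sum c_{\omega,j}^2\leq\text{the number of orbits of $e$ on $U$},
\end{equation}
with equality if all nonzero orbits have length $l$.

Our first lemma is an analogue, without coprimeness but for nearly abelian groups only, of the multiplicity theorem of Hartley and Isaacs \cite{HI}.

\begin{lemma}\label{dense}
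There is $\eps=\eps(n)>0$ with the following property. Let $A$ act on a nearly abelian group $Q$, let $E=\langle g\rangle\leq A$, and let $X$ be an irreducible $k_r[QE]$-module. If a polynomial in $g$ is nonzero on $X$, then it has rank at least $\eps\dim X$. In particular, if $g$ has a Jordan block with eigenvalue $\xi$ and size at least $\nu$, then it has at least $\eps\dim X$ such blocks.
\end{lemma}

\begin{proof}
The module $X$ is induced from an extension $Y$ of some $\psi\in\Irr_r(Q)$ to $QE_\psi$. Take $P=Q/\ker\psi$ and $E_\psi=\langle e\rangle$. It suffices to find an $\hat e$-invariant series of $Y$ in which at least $\eps_0(n)\dim Y$ factors have the same minimal polynomial as $Y$. Indeed, such a series induces one of $X$, and the rank of a map is at least the sum of its ranks on the factors.

Write $Y=Y_0\otimes Y_1\otimes\dots\otimes Y_s$, where $Y_0$ belongs to the primes greater than $4n^2$. The other factors come from splitting the remaining Sylow subgroups of $U$ into orthogonally indecomposable $e$-modules. Each of these modules is generated by at most two vectors \cite{Wall}, so $\dim Y_j\leq(4n^2)^n$ for $j\geq1$.

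Apply \eqref{count} to $Y_0$, with $d=\dim Y_0$. Here $e$ acts coprimely, so the fixed subgroup of each nontrivial power has index greater than $4n^2$. Hence
\[
\sum\Bigl(c_{\omega,j}-\frac dl\Bigr)^2\leq\frac{d^2}{l}\Bigl(1+\frac{l}{4n^2}\Bigr)-\frac{d^2}l=\frac{d^2}{4n^2}.
\]
Thus every $c_{\omega,j}$ is at least $d/2n$, and $Y_0$ contains a direct sum of at least $d/2n$ copies of $k_r[x]/(x^l-1)$.

The minimal polynomial of a tensor product depends only on those of its factors. If adding a factor does not raise its degree, then the polynomial is only rescaled. The degree is at most $n$, so a greedy choice gives a product $Y'$ of at most $n$ of $Y_1,\dots,Y_s$ such that $Y_0\otimes Y'$ attains the degree for $Y$. Take a full invariant flag in the product of the unused factors. Tensor each of its quotients with $Y'$ and with each of the copies in $Y_0$. The resulting sections have the same minimal polynomial as $Y$, and there are at least $\dim Y/(2n(4n^2)^{n^2})$ of them.

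For the last assertion, use the minimal polynomial of $g$ divided by $x-\xi$.
\end{proof}

For the rest of this section $P$ is an $r$-group. Let $u$ and $e_0$ be the $r$-part and the $r'$-part of $e$, and put $\partial=u-1$ on $U$. For an eigenvalue $\xi$ of $e$ on $\widetilde U$, let $U_\xi$ be the sum of the primary components of $U$ belonging to $\xi$ and $\xi^{-1}$. This is an orthogonal summand of $U$, and we write $Y_\xi$ for the corresponding factor of $Y$. The next lemma applies the covering criterion of \cite[Lemma 2.4]{GPS} to an affine space of characters.

\begin{lemma}\label{iso}
Let $I$ be a $u$-invariant totally isotropic subspace of $U_\xi$. If $\xi\neq1$, assume that $I$ contains an irreducible $e$-submodule $I_0$. Let $\rho$ be the order of $u$ on the preimage $M$ of $I$ in $P$. Then $\rho\,o(\xi)$ is a width of $Y_\xi$.
\end{lemma}

\begin{proof}
Put $I_0=0$ if $\xi=1$, and let $M_0$ be the preimage of $I_0$. The group $M$ is abelian. Its characters on $Y_\xi$ are all the extensions of the central character. They form an affine space over $\F_r$ and separate the elements of $M$. So if $\rho>1$, then $u^{\rho/r}$ fixes a proportion at most $1/r$ of them.

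If $\xi\neq1$, then $e_0$ fixes exactly one character of $M_0$ on $Y_\xi$, and moves the others in cycles of length $o(\xi)$. The element $u$ fixes that character and centralises $I_0$, so it fixes them all. Moreover $1/|I_0|+1/r<1$.

In all cases, therefore, there is a character $\eta$ of $M$ in a $u$-cycle of length $\rho$, whose restriction to $M_0$ is in an $e$-cycle of length $o(\xi)$. On the preimage of $U_\xi$, the element $e^{o(\xi)}$ acts as a generator of $\langle u\rangle$. Apply Lemma~\ref{width}(a) twice.
\end{proof}

Let $\rho\geq1$ be a power of $r$, and suppose that $e$ has a Jordan block on $\widetilde U$ with eigenvalue $\xi$ and size at least $\rho$. We call $(\xi,\rho)$ \emph{thin} if there is only one such block, its size is $\rho$, the root $\xi^{-1}$ is a Galois conjugate of $\xi$, and either $\rho=1$ or $r=2$.

\begin{lemma}\label{thick}
If $(\xi,\rho)$ is not thin, then $\rho\,o(\xi)$ is a width of $Y_\xi$.
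\end{lemma}

\begin{proof}
We apply Lemma~\ref{iso}, with $I_0=0$ if $\xi=1$. If $\xi^{-1}$ is not conjugate to $\xi$, take for $I$ the primary component of $\xi$. Otherwise let $\nu\geq\rho$ be the largest block size, so that $\partial^\nu=0$ on $U_\xi$. Let $F=\F_r(\xi)$ act on $U_\xi$ through $e_0$. The adjoint of $\partial$ is $-u^{-1}\partial$. Note that $u$ has order at least $\rho$ on a cyclic $u$-module of dimension greater than $\rho/r$.

Suppose that $\nu>\rho$, or that $\nu=\rho>1$ and $r$ is odd. Choose $w$ with $w\partial^{\nu-1}\neq0$, and put $v=w\partial^{\lfloor\nu/2\rfloor}$ and $I_0=Fw\partial^{\nu-1}$. The $u$-module generated by $v$ has dimension $\lceil\nu/2\rceil>\rho/r$. It is totally isotropic, since $\partial^\nu=0$ and $\beta(v,v)=0$. Both it and $I_0$ lie in $U_\xi\partial$, which is perpendicular to $I_0$. Take their sum for $I$.

In the remaining case $\nu=\rho$, either $\nu=1$ or $r=2$, and there are at least two blocks of size $\nu$. The form
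\[
\gamma(w,w')=\beta(w,w'\partial^{\nu-1})
\]
is nondegenerate and $e_0$-invariant on $U_\xi/\ker\partial^{\nu-1}$, which has $F$-dimension at least $2$. It is alternating if $\nu=1$ and symmetric if $r=2$. There is $w\notin\ker\partial^{\nu-1}$ with $\gamma(w,Fw)=0$. Indeed, if $\xi=\pm1$, then $w\mapsto\gamma(w,w)$ is linear. Otherwise $\gamma$ is the trace of a hermitian or skew-hermitian form, and such a form has an isotropic vector.

Put $I_0=Fw\partial^{\nu-1}$. If $\nu=1$, take $I=I_0$. Otherwise put $v=w\partial^{\nu/2-1}$. Then $\beta(v,v\partial)=\gamma(w,w)=0$, the form $\beta(v,v\partial^j)$ vanishes for $j\geq2$, and $v$ is perpendicular to $I_0$. The $u$-module generated by $v$ has dimension $\nu/2+1$, and we take its sum with $I_0$ for $I$.
\end{proof}

\begin{lemma}\label{thin}
Suppose that $(\xi,\rho)$ is thin.
\begin{enumerate}
\item[(a)] Let $\rho=1$ and $l=o(\xi)$. After scaling, the minimal polynomial of $\hat e$ on $Y_\xi$ is $x^l-1$ or $(x^l-1)/(x-1)$. In the second case $l=\dim Y_\xi+1$.
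\item[(b)] Let $\rho>1$ and $\xi=1$. If some $w\in U_1$ with $w\partial^{\rho-1}\neq0$ has a preimage in $P$ fixed by $u^\rho$, then $\rho$ is a width of $Y_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Here $U_\xi$ is irreducible. The element $u$ is trivial on $U_\xi$ and commutes with $e_0$, which has no nonzero fixed vector, so $u$ centralises the preimage of $U_\xi$. Hence $e$ has order $l$ on this preimage, and equality holds in \eqref{count}. With $d=\dim Y_\xi$ we obtain $l\sum c_{\omega,j}^2-d^2=l-1$. The left side is the sum of the squared differences over all unordered pairs of the $l$ numbers $c_{\omega,j}$. If $z\geq1$ of these numbers vanish, then this sum is at least $z(l-z)$. So $z\in\{1,l-1\}$ and all the nonzero numbers equal $1$. Since $d>1$, we get $z=1$ and $d=l-1$.

(b) Here $r=2$. Put $b=u^{\rho/2}$. The form $\gamma$ above lives on a space of dimension one, so $\gamma(w,w)=1$. Now $\partial^{\rho-1}=1+u+\dots+u^{\rho-1}$ and $\beta(w,wu^j)=\beta(w,wu^{\rho-j})$. Hence $\beta(w,wb)=1$.

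Let $z$ be a preimage of $w$ fixed by $b^2$, and put $y=z^{-1}z^b$. Then $y^b=y^{-1}$. As $z^2$ is central, $(zy)^2=z^2$, and so $y^2=[z,y]\neq1$. Thus $b$ acts nontrivially on the preimage of the totally isotropic subspace $U_1\partial^{\rho/2}$. Apply Lemma~\ref{iso}.
\end{proof}

\section{Raising the depth}\label{step}

In this section $A$ acts on a nearly abelian group $Q$, and $\eps$ is as in Lemma~\ref{dense}. For a subgroup $E\leq A$ we use the generator $e=a^{|A:E|}$.

\begin{lemma}\label{restrict}
Let $\psi\in\Irr_r(Q)$ have foot $C$, let $E\leq A$, and put $t=|E:E\cap C|$. Let $X$ be an irreducible $k_r[QE]$-module lying over $\psi$. Then, for some $\zeta$, the $e$-module $X$ contains a direct sum of $|A_\psi:C(A_\psi\cap E)|$ copies of $k_r[x]/(x^t-\zeta)$.

Suppose further that $X$ is a section of a $QA$-module on which $a$ has no eigenvalue $1$. If $C\leq E$, then $\zeta\neq1$. Consequently, whether or not $C\leq E$,
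\[
\alpha\bigl(|A:E|\,t\,o(\zeta)\bigr)>\alpha(|A:C|).
\]
\end{lemma}

\begin{proof}
Let $\hat\psi$ extend $\psi$ to $QA_\psi$ and contain the module induced from a linear character $\chi$ of $C$. Then $X$ is induced from $\hat\psi\otimes\omega$, for a linear character $\omega$ of $A_\psi\cap E$. Mackey's formula gives the first assertion, with $\zeta=(\chi\omega)(e^t)$.

The $\psi$-homogeneous component of the given $QA$-module is $\hat\psi\otimes M$, where $M$ is an $A_\psi$-module having a composition factor that extends $\omega$. So if $C\leq E$, then the $QA$-module has an $A$-section induced from the character $\chi\omega$ of $C$. This character is nontrivial because $a$ has no eigenvalue $1$. Finally, $|A:E|t=|A:E\cap C|$.
\end{proof}

\begin{lemma}\label{bad}
Let $V$ be a finite $\F_rA$-module with a series whose factors are $QA$-modules. Call $\psi$ \emph{bad for $V$} if $a$ has eigenvalue $1$ on some irreducible $k_r[QA]$-constituent of these factors that lies over $\psi$. The bad modules have total mass $O(\|C_V(a)\|)$.
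\end{lemma}

\begin{proof}
Each $A$-orbit of bad modules has its own constituent $X$, whose dimension is the sum of the dimensions in the orbit. By Lemma~\ref{dense}, $X$ contributes at least $\eps\dim X$ to the dimension of the generalised $1$-eigenspace of $a$ on $V$. That dimension is at most $n\dim C_V(a)$.
\end{proof}

We assume the following until the end of the section.

\begin{hypothesis}\label{hyp}
The group $Q$ is an $r'$-group, and $QA$ acts on an $r$-group $P$. There is a $QA$-invariant subgroup $Z\leq Z(P)$, centralised by $Q$, such that $V=P/Z$ is elementary abelian and $C_V(a)=0$. Every constituent of $Q$ on $\widetilde V$ has depth at least $i$, where $i\geq1$.
\end{hypothesis}

Then $C_V(Q)=0$ and $P'$ is elementary abelian. Each $\varphi\in\Hom(P',\F_r)$ gives a $Q$-invariant alternating form $\beta_\varphi(v,w)=\varphi([v,w])$ on $V$.

Call a constituent $\psi$ of $\widetilde V$ \emph{exceptional} if $\dim\psi\leq1/\eps$ and there exist $\varphi$, $E$, $\xi$ and $\nu$ as follows. The subgroup $E\leq A$ contains $A_\psi$ and fixes $\varphi$. On $\widetilde V/\mathrm{rad}\,\beta_\varphi$, the element $e$ has exactly one Jordan block with eigenvalue $\xi$ and size at least $\nu$. This block occurs in the summand belonging to the $E$-conjugates of $\psi$. The set of exceptional constituents is closed under $A$ and under Galois conjugation.

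\begin{lemma}\label{exc}
The exceptional constituents have total mass $O(\|C_{P'}(a)\|)$.
\end{lemma}

\begin{proof}
Fix one of the at most $n^3$ triples $(E,\xi,\nu)$. Let $\pi$ be the projection of $\widetilde V$ onto the generalised $\xi$-eigenspace of $e$, followed by $(e-\xi)^{\nu-1}$. It commutes with $A$. Let $A_0$ be the Hall $r'$-subgroup of $A$. For $\psi$ exceptional with respect to this triple and $\varphi$, put $\bar\varphi=\sum_{g\in A_0}\varphi^g$. Then
\[
\beta_{\bar\varphi}(v\pi,w)=\sum_{g\in A_0}\beta_\varphi(v^g\pi,w^g).
\]
The map $\pi$ sends a homogeneous component into $\mathrm{rad}\,\beta_\varphi$ unless it belongs to an $E$-conjugate of $\psi$. So the sum vanishes if $v$ lies in a component belonging to no $A$-conjugate of $\psi$.

On the other hand, there are $v$ in the sum of the components of the $E$-conjugates of $\psi$, and $w\in\widetilde V$, with $\beta_\varphi(v\pi,w)\neq0$. For these, the terms with $g\notin E$ vanish because $A_\psi\leq E$. The sum is then $|A_0\cap E|\,\beta_\varphi(v\pi,w)\neq0$.

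Hence the functionals $\bar\varphi$ arising from different $A$-orbits of $\psi$ are linearly independent. They lie in a space of dimension $\dim C_{P'}(A_0)\leq n\dim C_{P'}(a)$, and each orbit has mass at most $(n/\eps)\log r$.
\end{proof}

Let $\theta\in\Irr_s(P)$ with $s\neq r$, and let $\varphi$ be the character by which $Z$ acts. Identify the $r$th roots of unity in $k_s$ with $\F_r$, so that $\beta_\varphi$ is defined, and let $R\leq V$ be its radical. The preimage of $R$ acts on $\theta$ by scalars. Modulo $\ker\varphi$, this preimage is abelian and is the direct product of $Z/\ker\varphi$ and its commutator with $Q$. The second factor is canonically isomorphic to $R$. So $\theta$ determines a functional $\lambda\in R^*$. For $g\in Q$, the conjugate $\theta^g$ has the same $\varphi$ and has functional $\lambda^g$. We treat the cases $\lambda\neq0$ and $\lambda=0$ separately.

\begin{lemma}\label{linear}
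If $\lambda\neq0$, then a proportion at least $\eps/n$ of the $Q$-conjugates of $\theta$ have depth greater than $i$.
\end{lemma}

\begin{proof}
Let $E=A_\varphi$. The $k_r[QE]$-module generated by $\lambda$ in $\widetilde R^*$ has an irreducible quotient $X$. Let $v$ be the image of $\lambda$. The dual of $X$ is a section of $\widetilde V$. By Lemmas~\ref{restrict} and~\ref{width}(c), the minimal polynomial $h$ of $e$ on $X$ is divisible by $(x-\xi)^\rho$, where $\rho$ is a power of $r$ and $\alpha(|A:E|\,\rho\,o(\xi))>i$.

Put $f=h/(x-\xi)$. Suppose that $g\in Q$ and $v^gf(e)\neq0$. Then $(x-\xi)^\rho$ divides every polynomial in $e$ that annihilates $v^g$. So the $e$-cycle of $\lambda^g$ has length divisible by $\rho\,o(\xi)$. The stabiliser of $\theta^g$ lies in $E$ and fixes $\lambda^g$, and therefore $\theta^g$ has depth greater than $i$.

By Lemma~\ref{dense}, $f(e)$ has rank at least $\eps\dim X$. The $E$-translates of the span of $v^Q$ generate $X$, so $f(e)$ has rank at least $(\eps/n)\dim X$ on this span. Now apply Lemma~\ref{ratio}.
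\end{proof}

\begin{lemma}\label{nonlinear}
If $\lambda=0$ and some non-exceptional $\psi$ occurs in $\widetilde V/\widetilde R$, then $\theta$ is $Q$-invariant and has depth greater than $i$.
\end{lemma}

\begin{proof}
The module $\theta$ is determined by $\varphi$ and $\lambda$, so it is $Q$-invariant. Put $E=A_\theta$. Then $QE$ acts on $\bar P=P/\ker\theta$ and centralises $Z(\bar P)$. We use Section~\ref{symp} for $\bar P$, with $Y=\theta$ and $U=V/R$.

Let $C$ be a foot of $\psi$ with $\alpha(|A:C|)\geq i$. Let $X$ be an irreducible $QE$-submodule of $\widetilde U$ over $\psi$. Take $t$ and $\zeta$ from Lemma~\ref{restrict}, take $\xi$ from Lemma~\ref{width}(c), and put $\rho=t_r$.

If $(\xi,\rho)$ is not thin, then $t\,o(\zeta)$ is a width of $Y$ by Lemma~\ref{thick}, and Lemma~\ref{restrict} finishes the proof. So assume that it is thin. If $C\leq E$, then Lemma~\ref{restrict} gives $A_\psi\leq E$ and Lemma~\ref{dense} gives $\dim\psi\leq1/\eps$. Then $\psi$ is exceptional, which is excluded. Hence $E\cap C<C$ and $\alpha(|A:E|t)>i$. It now suffices to find a width $t^*$ of $Y$ with $\alpha(t^*)\geq\alpha(t)$.

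\medskip\noindent\emph{Case: $\zeta\neq1$ and $\rho>1$.}
Here $r=2$ and $(\xi,\rho/2)$ is not thin. Lemma~\ref{thick} gives $t^*=t\,o(\zeta)/2$.

\medskip\noindent\emph{Case: $\zeta\neq1$ and $\rho=1$.}
The polynomial $x^{o(\xi)}-1$ is a product of $o(\zeta)\geq2$ factors of the form $x^t-\omega$. At least one survives the removal of a linear factor, so Lemma~\ref{thin}(a) gives $t^*=t$.

\medskip\noindent\emph{Case: $\zeta=1$ and $\rho=1$.}
Here $o(\xi)=t$. By Lemma~\ref{thin}(a), we may assume that $t-1$ is a power of $r$ greater than $1$, and that $\hat e$ has minimal polynomial $(x^t-1)/(x-1)$ on $Y_\xi$.

Suppose that $r=2$. Then $t$ is odd, and so is the length of the $E$-orbit of $\psi$. As $|Q|$ is odd and $\psi$ is nontrivial, $\psi$ is not self-dual. Hence its dual $\psi^*$ is not $E$-conjugate to $\psi$. The summands of $\widetilde U$ belonging to the $E$-orbits of $\psi$ and $\psi^*$ are dual to each other, and the first has both $\xi$ and $\xi^{-1}$ as eigenvalues. So $\xi$ occurs twice, contradicting thinness.

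Thus $r$ is odd and $t\geq4$ is even. Then $-1$ is an eigenvalue of $e$ on $X$. The pair $(-1,1)$ is not thin, because $U_{-1}$ has even dimension, so $Y_{-1}$ has width $2$. On $Y_\xi$, the minimal polynomial of $\hat e^{\,2}$ divides $x^{t/2}-1$ and has degree at least $(t-1)/2$. Hence $\hat e^{\,2}$ has width $t/2$ there, and Lemma~\ref{width}(b) gives $t^*=t$.

\medskip\noindent\emph{Case: $\zeta=1$ and $\rho>1$.}
Here $r=2$, and $X$ has a Jordan block of size at least $\rho$ with eigenvalue $1$. We claim that $\rho$ is a width of $Y_1$. By Lemma~\ref{thick} we may assume that $(1,\rho)$ is thin.

Put $g=u^\rho$, taking $u$ in $E$. Then $g\in E\cap C\leq A_\psi$. Let $W\leq U$ be the homogeneous $\F_2Q$-component belonging to an $E$-conjugate $\psi'$ of $\psi$. Choose $z\in Q$ acting on $\psi'$ as a scalar other than $1$. Then $z$ has no nonzero fixed vector on $W$. Also $[z,g]\in\ker\psi'$, so $z$ and $g$ commute on the preimage of $W$ in $\bar P$. Commutation with $g$ therefore defines a $z$-invariant homomorphism $C_W(g)\to Z(\bar P)$, which must be trivial. Thus $g$ centralises the preimage of $C_W(g)$.

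The sum of these components $W$ contains a vector $w\in U_1$ with $w\partial^{\rho-1}\neq0$. As $g$ fixes $w$ and preserves each $W$, it fixes the preimages of $w$. Lemma~\ref{thin}(b) proves the claim. If $t\neq\rho$, then $\xi\neq1$ and $(\xi,1)$ is not thin, so $Y_\xi$ has the odd width $t/\rho$. Lemma~\ref{width}(b) gives $t^*=t$.
\end{proof}

\begin{proposition}\label{onestep}
Assume Hypothesis~$\ref{hyp}$. Let $\Theta$ be a finite $Q$-invariant subset of $\bigcup_{s\neq r}\Irr_s(P)$, with kernel $K$. Let $\Theta^+$ consist of its members of depth greater than $i$, and let $\Psi$ be the set of constituents of $Q$ on $(P/KZ)\otimes k_r$. Then
\[
\|\Psi\|=O\bigl(\|P:\ker\Theta^+\|+\|C_{P'}(a)\|\bigr).
\]
\end{proposition}

\begin{proof}
Let $V_0\leq V$ be the sum of the homogeneous components of the non-exceptional constituents. Let $L$ be the commutator of its preimage with $Q$, so that $LZ/Z=V_0$. Let $\Theta_0$ consist of the members of $\Theta$ that are nontrivial on $L$.

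If $\theta\in\Theta_0$ has $\lambda=0$, then $V_0\not\leq R$. So Lemmas~\ref{linear} and~\ref{nonlinear} show that $\Theta^+$ contains a proportion at least $\eps/n$ of each $Q$-orbit in $\Theta_0$. Since $L\cap\ker\Theta_0=L\cap K$, Lemma~\ref{shearer} gives
\[
\|P:\ker\Theta^+\|\geq\frac\eps n\|P:\ker\Theta_0\|\geq\frac\eps n\|LKZ:KZ\|.
\]
Every non-exceptional member of $\Psi$ occurs in $LKZ/KZ$. Now use Lemma~\ref{exc}.
\end{proof}

\section{Descending the Fitting series}\label{series}

Let $A$ act on a finite soluble group $G$. Put $\mu=\|C_G(a)\|$, $\alpha=\alpha(n)$, $F_j=F_j(G)$ and $N_j=F_j/F_{j-1}$.

By Thompson's critical subgroup theorem \cite[Theorem 5.3.11]{Gor}, the group $O_r(N_j)$ has a characteristic subgroup $D_{j,r}$ with the following properties. The quotient $D_{j,r}/Z(D_{j,r})$ is elementary abelian and is centralised by $O_r(N_j)$. Every nontrivial $r'$-automorphism of $O_r(N_j)$ acts nontrivially on $D_{j,r}$. Put
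\[
V_j^1=\prod_r\Omega_1(Z(D_{j,r})),\qquad V_j^2=\prod_rD_{j,r}/Z(D_{j,r}).
\]

Let $Q\leq N_{j+1}$, and let $\widehat Q$ be its preimage in $G/F_{j-1}$. The group $N_j$ acts trivially on the $\widehat Q$-composition factors of $V_j^\tau$, so these are $Q$-modules. Let $\Irr(Q,V_j^\tau)$ be the set of their absolutely irreducible constituents. It is invariant under the normaliser of $Q$ in $GA$. Put $K_{j+1}=\ker\Irr(N_{j+1},V_j^1)$.

\begin{lemma}\label{faithful}
Every $r'$-element of $\widehat K_{j+1}$ centralises $Z(D_{j,r})$. For $Q\leq N_{j+1}$, the kernel of $\Irr(Q,V_j^1)$ is $Q\cap K_{j+1}$, and the kernel of $\Irr(Q\cap K_{j+1},V_j^2)$ is trivial.
\end{lemma}

\begin{proof}
The first assertion follows from coprime action, and the second from the definition. Lift a $q$-element of the last kernel to a $q$-element $y$ of $G/F_{j-1}$. For $r\neq q$, it centralises $D_{j,r}$ and hence $O_r(N_j)$. So $y$ lies in the centraliser of $O_{q'}(N_j)$ in the preimage of $O_q(N_{j+1})$. This centraliser is normal in $G/F_{j-1}$. It has a central Hall $q'$-subgroup, so it is nilpotent. Hence $y\in N_j$.
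\end{proof}

For $P\leq N_j$ with $j\geq2$, define
\[
P^{(1)}=P,\qquad \bar P^{(1)}=P/(P\cap K_j),\qquad P^{(2)}=\bar P^{(2)}=P\cap K_j .
\]
By Lemma~\ref{faithful}, $\bar P^{(\sigma)}$ is the group induced by $P^{(\sigma)}$ on the modules in $\Irr(P^{(\sigma)},V_{j-1}^\sigma)$.

\begin{proposition}\label{descent}
Every $A$-invariant abelian subgroup $B$ of $N_{\alpha+1}$ satisfies $\|B\|=O(\mu)$.
\end{proposition}

\begin{proof}
We prove the following by induction on $i$, for $1\leq i\leq\alpha$ and $j=\alpha+1-i$.

\begin{quote}
$(*_i)$ There are $\tau\in\{1,2\}$ and an $A$-invariant nearly abelian subgroup $Q\leq N_{j+1}$, with $Q\leq K_{j+1}$ if $\tau=2$, such that the set $\Psi$ of members of $\Irr(Q,V_j^\tau)$ of depth at least $i$ satisfies $\|B\|=O(\|\Psi\|+\mu)$.
\end{quote}

This is enough. For $i=\alpha$, each $\psi\in\Psi$ has foot $1$. By Lemma~\ref{restrict}, every irreducible $QA$-module over $\psi$ then contains the regular $A$-module. So $\psi$ is bad for the relevant Sylow subgroup of $V_1^\tau$, and Lemma~\ref{bad} gives $\|\Psi\|=O(\mu)$. Here and below, sums over primes cause no loss: $a$ has at most $2^\mu$ fixed points on a product of invariant sections of different Sylow subgroups of $N_j$.

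For $(*_1)$, choose $\tau$ with $\|\bar B^{(\tau)}\|\geq\|B\|/2$, and take $Q=B^{(\tau)}$. A character of depth $0$ is fixed by $a$, so it is trivial on $[\bar B^{(\tau)},a]$. Hence $\Psi$ is faithful on this subgroup, whose index is at most $2^\mu$. Now use \eqref{PW}.

Assume $(*_i)$ with $i<\alpha$. In each case below we construct a subgroup $P\leq N_j$ and choose $\sigma\in\{1,2\}$. We write $\Psi^+$ for the set of members of $\Irr(P^{(\sigma)},V_{j-1}^\sigma)$ of depth greater than $i$. We show that $\|\Psi\|=O(\|\Psi^+\|+\mu)$, which gives $(*_{i+1})$.

\medskip\noindent\emph{Case: $\tau=1$.}
Take $P=V_j^1$. Delete from $\Psi$ the modules that are bad for a Sylow subgroup of $P$, leaving $\Psi^\circ$. By Lemma~\ref{bad}, the mass drops by $O(\mu)$. Choose $\sigma$ so that the members of $\Psi^\circ$ occurring in $\bar P^{(\sigma)}$ have mass at least $\|\Psi^\circ\|/2$.

Let $\Delta_r\in\F_r[x]$ be the least common multiple of the polynomials $x^l-1$ with $l\mid n$ and $\alpha(l)\leq i$. Let $L\leq\bar P^{(\sigma)}$ be the product, over all $r$, of the images of $\Delta_r(a)$ on the Sylow $r$-subgroup. By Lemmas~\ref{restrict} and~\ref{width}(c), $\Delta_r(a)$ is nonzero on each irreducible $k_r[QA]$-constituent lying over a member of $\Psi^\circ$. So Lemma~\ref{dense} gives $\|L\|\geq\eps\|\Psi^\circ\|/2$.

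A character of depth at most $i$ is fixed by some $a^l$ with $l\mid n$ and $\alpha(l)\leq i$, so it is trivial on $L$. Thus $\Psi^+$ is faithful on $L$, and $\|L\|\leq3\|\Psi^+\|$ by \eqref{PW}.

\medskip\noindent\emph{Case: $\tau=2$.}
We must first arrange Hypothesis~\ref{hyp}, since $a$ need not normalise any Hall subgroup of $\widehat Q$. Fix a prime $r$. Put $D=D_{j,r}$, $Z_r=Z(D)$ and $V_r=D/Z_r$. Let $H_r$ be the subgroup of $\widehat Q$ generated by its $r'$-elements. It centralises $Z_r$ by Lemma~\ref{faithful}.

Let $T_r$ be the group of automorphisms of $D$ induced by $H_r\cap O_r(N_j)$. It is a normal Sylow $r$-subgroup of the group induced by $H_r$, and the quotient is a quotient of $Q_{r'}$. As $T_r$ centralises $Z_r$ and $V_r$, it is a $Q_{r'}A$-submodule of $\Hom(V_r,Z_r)$. It is also an $A$-invariant section of $O_r(N_j)$.

For each $r$, delete from $\Psi$ those $\psi\in\Irr_r(Q)$ such that $\psi$ is bad for $V_r$ or $\psi^*$ is bad for $T_r$. The remaining set $\Psi^\circ$ is closed under $A$ and under Galois conjugation. By Lemma~\ref{bad}, the mass drops by $O(\mu)$. Let $P_r\leq D$ be the preimage of the sum of the homogeneous $Q_{r'}$-components of $V_r$ belonging to $\Psi^\circ$. Then $P_r$ is normalised by $H_r$ and by $A$, and $a$ has no nonzero fixed vector on $P_r/Z_r$.

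Since $Q_{r'}$ centralises $Z_r$, only the components of $T_r$ dual to members of $\Psi^\circ$ can act nontrivially on $P_r$. Hence $a$ is fixed-point-free on the abelian group $\bar T$ induced by $T_r$ on $P_r$. In the group induced by $H_r$ on $P_r$, take a complement $S$ to $\bar T$. Then $S^a=S^y$ for some $y\in\bar T$. We can solve $yz^a=z$ with $z\in\bar T$, and then $a$ normalises $S^z$. Through $S^z$, the group $Q_{r'}A$ acts on $P_r$, with each element of $Q_{r'}$ acting as conjugation by an element of $H_r$. Hypothesis~\ref{hyp} now holds for $P_r$ and $Z_r$. It also holds for $P_r\cap K_j$ and $Z_r\cap K_j$.

Put $P=\prod_rP_r$. Each member of $\Psi^\circ$ occurs in some $P_r/(P_r\cap K_j)Z_r$ or in some $(P_r\cap K_j)/(Z_r\cap K_j)$. Take $\sigma=1$ if the first kind has at least half the mass, and $\sigma=2$ otherwise.

Apply Proposition~\ref{onestep} to each $P_r^{(\sigma)}$, taking for $\Theta_r$ the members of $\Irr(P_r^{(\sigma)},V_{j-1}^\sigma)$ of characteristic other than $r$. This set is $H_r$-invariant, and hence $Q_{r'}$-invariant. Summing over $r$ gives
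\[
\|\Psi^\circ\|=O\Bigl(\sum_r\|P_r^{(\sigma)}:\ker\Theta_r^+\|+\mu\Bigr).
\]
Each member of $\Theta_r^+$ is a tensor factor of a member of $\Psi^+$. So the sum on the right is at most $\|P^{(\sigma)}:\ker\Psi^+\|$, which is at most $3\|\Psi^+\|$ by \eqref{PW}.

There are at most $\log n$ steps, so all the implied constants depend only on $n$.
\end{proof}

\section{Concluding remarks}\label{end}

It remains to assemble the results stated in Section~\ref{intro}.

\begin{proof}[Proof of Theorem~\ref{main}]
If $n=1$, then $|G|=m$ and the result is clear. Let $n>1$. Proposition~\ref{descent} and Lemma~\ref{nilp} give $\|N_{\alpha+1}\|=O(\mu^2)$. By Gasch\"utz's theorem, $G/F_{\alpha+1}$ acts faithfully and completely reducibly on $N_{\alpha+1}/\Phi(G/F_\alpha)$. The P\'alfy--Wolf theorem now gives $|G:F_\alpha|\leq|N_{\alpha+1}|^{13/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
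The construction is standard. Take a chain $A=A_0>A_1>\dots>A_\alpha=1$ with prime indices, and put $G_0=1$. Suppose that $G_i$ has Fitting height $i$, that $C_{G_i}(a)=1$, and that $A_i$ centralises $G_i$. Choose a prime $s\equiv1\pmod n$ not dividing $|G_i|$, and a character $A_i\to\F_s^\times$ with kernel $A_{i+1}$. Let $V$ be the module induced from this character to $G_iA$.

Then $G_i$ is faithful on $V$, and $A_i$ acts on $V$ by scalars with kernel $A_{i+1}$. So $G_{i+1}=V\rtimes G_i$ has the same three properties with $i+1$ in place of $i$. The element $a$ has order $n$ on $G_\alpha$, and the direct powers of $G_\alpha$ are the required groups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Hartley's theorem \cite{Har} states that a finite group with an automorphism of order $n$ and at most $m$ fixed points has soluble radical of index bounded in terms of $m$ and $n$. Apply Theorem~\ref{main} to the radical.
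\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
By Corollary~\ref{cor1}, there is an integer $f$ such that each finite subgroup containing the given element has a soluble normal subgroup of index at most $f$ and Fitting height at most $\alpha(n)$. The sets of such subgroups are finite and nonempty, and they form an inverse system under intersection. A point of the inverse limit gives a subgroup $L$ of index at most $f$, all of whose finite subgroups are soluble of Fitting height at most $\alpha(n)$.

The union of the nilpotent residuals of the finite subgroups of $L$ is a characteristic subgroup with locally nilpotent quotient. Its finite subgroups have Fitting height at most $\alpha(n)-1$, and the result follows by induction.
\end{proof}

\end{document}
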